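\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[myheadings]{fullpage}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\on}{\operatorname}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gk}{\widehat{\mathfrak{g}}_\kappa}
\newcommand{\cgk}{\widehat{\check{\mathfrak{g}}}_{\check{\kappa}}}
\newcommand{\cG}{\check{G}}
\newcommand{\ck}{\check{\kappa}}
\newcommand{\bk}{\bar{\kappa}}
\newcommand{\crho}{\check{\rho}}
\newcommand{\cPsi}{\check{\Psi}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Whit}{\mathsf{Whit}}
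\newcommand{\KL}{\mathsf{KL}}
\newcommand{\cKL}{\check{\mathsf{K}}\mathsf{L}}
\newcommand{\Sph}{\mathsf{Sph}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\DS}{\on{DS}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ind}{\on{ind}}
\newcommand{\Ran}{\on{Ran}}
\newcommand{\aff}{\on{aff}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\mod}{\text{\textendash}\mathsf{mod}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{pro}[subsubsection]{Proposition}
\newtheorem{conj}[subsubsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{re}[subsubsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The factorizable fundamental local equivalence at all nondegenerate levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
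Gaitsgory and Lurie conjectured that twisted Whittaker $D$-modules on the affine Grassmannian of a reductive group form the same factorization category as the Kazhdan--Lusztig category of the dual group at the dual level. We prove this at every nondegenerate level, by embedding both sides into modules over the affine $\sW$-algebra. We also prove the version for the affine flag variety, as an equivalence of DG categories, at every nondegenerate level.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $G$ be a connected reductive group over $\bC$, with Langlands dual $\cG$. The quantum geometric Langlands program relates $G$ at a nondegenerate level $\kappa$ to $\cG$ at the dual level $\ck$. Its oldest theorem is the Feigin--Frenkel isomorphism of affine $\sW$-algebras \cite{FF}. Its basic local conjecture is the \emph{fundamental local equivalence}, which is meant to take over the role of geometric Satake. In this paper we deduce the second from the first.

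\subsection{}
Write $\Whit_\kappa(G)$ and $\Whit_\kappa^{\aff}$ for the DG categories of $\kappa$-twisted Whittaker $D$-modules on the affine Grassmannian and on the affine flag variety of $G$. Write
\[
\KL_{\ck}(\cG)=\cgk\mod^{\fL^+\cG}
\]
for the Kazhdan--Lusztig category. Both $\Whit_\kappa(G)$ and $\KL_{\ck}(\cG)$ extend to factorization categories on any smooth curve.

\begin{conj}[Gaitsgory--Lurie, \cite{Ga1}, \cite{Ga3}]\label{c:sph}
There is an equivalence of factorization categories
\[
\Whit_\kappa(G)\simeq \KL_{\ck}(\cG).
\]
\end{conj}

\begin{conj}[Gaitsgory, \cite{Ga2}]\label{c:tame}
There is an equivalence of DG categories
\[
\Whit_\kappa^{\aff}\simeq \cgk\mod^{\check I}.
\]
\end{conj}

Campbell--Dhillon--Raskin \cite{CDR} proved Conjecture \ref{c:tame}, and the equivalence of DG categories underlying Conjecture \ref{c:sph}, for \emph{good} $\kappa$. This means that on each simple factor, $\kappa$ is irrational or has denominator prime to the bad primes. Their equivalences are built block by block and depend on choices, and they do not address factorization. We remove the hypothesis and obtain the factorization structure.

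\begin{theo}\label{t:main}
Conjectures \ref{c:sph} and \ref{c:tame} hold for every connected reductive group $G$ and every nondegenerate level $\kappa$.
\end{theo}

\subsection{}
At negative levels the spherical equivalence is canonical. Let $\sW$ denote the common $\sW$-algebra of $(\fg,\kappa)$ and $(\check\fg,\ck)$. Drinfeld--Sokolov reduction gives a functor $\cPsi$ on $\KL_{\ck}(\cG)$. Global sections followed by Drinfeld--Sokolov reduction give a functor $\Phi$ on $\Whit_\kappa(G)$. Both are factorization functors, and $\sW$ acts on their cohomology.

\begin{theo}\label{t:neg}
Let $\kappa$ be negative. There is a factorization equivalence
\[
\mathsf F:\KL_{\ck}(\cG)\xrightarrow{\sim}\Whit_\kappa(G)
\]
with a factorization isomorphism $\Phi\circ\mathsf F\simeq\cPsi$ that is $\sW$-linear on cohomology. This pair is unique up to a contractible choice. The functor $\mathsf F$ is $t$-exact, and at a point it takes Weyl modules, dual Weyl modules and simple modules to the standard, costandard and simple sheaves with the same labels.
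\end{theo}

\begin{re}
One also expects the equivalence of Conjecture \ref{c:tame} to be compatible with the structures of factorization module category on its two sides. We do not prove this. We also do not discuss unital structures.
\end{re}

\subsection{Related works}

\subsubsection{}
For irrational $\kappa$, Conjecture \ref{c:sph} goes back to Gaitsgory \cite{Ga1}. His program for rational $\kappa$ passes through quantum groups; see \cite{Ga3}, and \cite{CF} for the Kac--Moody side. To our knowledge the factorizable conjecture has remained open at rational levels, good ones included. The limiting cases in which one of the two levels is critical are the subject of \cite{FGV}, \cite{AB}, \cite{FG2}, \cite{GLC} and \cite{Nam}.

\subsubsection{}
Dhillon--Li--Yun--Zhu \cite{DLYZ} proved quantum Langlands duality for affine Hecke categories at all levels, using Soergel bimodules. It was suggested in \cite{CDR} that such methods should also remove the goodness hypothesis from Conjecture \ref{c:tame}. Our proof is different.

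\subsubsection{}
The expectation that the equivalence intertwines $\Phi$ and $\cPsi$ is due to Gaitsgory; see the account in \cite[\S2]{AF}. Arakawa--Frenkel \cite{AF} proved the corresponding isomorphisms of $\sW$-modules at irrational levels, and showed that they fail in general at rational ones. Theorem \ref{t:neg} explains what happens at negative rational levels: their module $T_{0,\mu}$ is the reduction of the \emph{dual} Weyl module. At irrational levels, Creutzig--Dhillon--Nakatsuka \cite{CDN} study the tensor category of $\sW$-modules obtained by reduction from the Kazhdan--Lusztig category. We rely throughout on Raskin's affine Skryabin theorem \cite{Ra}, and for Conjecture \ref{c:tame} on the localization theorem of Dhillon--Raskin \cite{DR}.

\subsection{Methods}
At a negative level, we show that $\Phi$ and $\cPsi$ embed the hearts of the two categories into $\sW$-modules, with images closed under subquotients. The images are not in general closed under extensions, so it is not enough to compare simple objects.

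Closure under subobjects is nevertheless the useful property. We show that it persists over powers of the curve. A flat family of $\sW$-modules therefore lies in the image as soon as its generic fibre does. Every object of the Kazhdan--Lusztig category is a subquotient of a sum of modules obtained by letting Weyl modules collide, so it remains to compare standard objects. We do this by deforming the level. The resulting functor is characterized by a lifting property, and this supplies all the compatibilities required of a factorization functor.

Section \ref{s:point} works at a point and Section \ref{s:ran} in families. Section \ref{s:tame} treats the affine flag variety. Levels that are not negative are handled in the appendix.

\section{Preliminary material}\label{s:prelim}

\subsection{Groups and levels}
Fix a pinning of $G$, with the usual notation $T,B,N,B^-,W_f,\rho,\crho$. Let $\Lambda$ and $\check\Lambda$ be the weight and coweight lattices, and $\widetilde W=W_f\ltimes\check\Lambda$. Let $I\subset\fL^+G$ be the Iwahori subgroup, and $\Gr=\fL G/\fL^+G$.

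The critical level $\kappa_c$ is $-\frac12$ times the Killing form. We put $\bk=\kappa-\kappa_c$, and also regard it as a map $\ft\to\ft^*$. The level $\kappa$ is \emph{nondegenerate} if $\bk$ is, and then $\ck-\ck_c$ is the form dual to $\bk$. On a simple factor, a nondegenerate level is \emph{positive} if $\bk$ is a positive rational multiple of the Killing form, and \emph{negative} otherwise. We call $\kappa$ negative if it is so on every simple factor. In that case $\ck$ is negative too.

Adding to $\kappa$ an integer multiple of the Killing form of a simple factor does not change the Whittaker categories, nor their factorization structure. The identification is given by a determinant line bundle.

\subsection{Hereditary functors}\label{ss:her}
Let $\theta$ be an exact, colimit-preserving functor between Grothendieck abelian categories. We call $\theta$ \emph{hereditary} if it is faithful and every subobject of $\theta(M)$ is $\theta(M')$ for a subobject $M'\subset M$.

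A hereditary functor is fully faithful, as one sees by considering graphs of morphisms. Its essential image is closed under subquotients and direct sums. If it is $\bC$-linear, it induces a hereditary functor on module objects over any $\bC$-algebra. A faithful $\theta$ is hereditary as soon as
\begin{equation}\label{e:her}
\text{every nonzero }Q\subset\theta(M)\text{ contains }\theta(M')\text{ for some nonzero }M'\subset M.
\end{equation}
Indeed, divide $M$ by its largest subobject whose image lies in a given $Q$, and apply \eqref{e:her} to the quotient.

\subsection{Families}

\subsubsection{}
Fix a smooth connected curve $X$ and a square root of $\omega_X$. We use the formalism of \cite[\S\S1--2 and Appendix B]{GLC}. Thus a factorization category assigns an $R$-linear DG category to each map $\on{Spec}R\to\Ran$, compatibly with base change and with disjoint unions of points. Functors between cocomplete categories are continuous. Loop groups are twisted by $\crho(\omega_X)$, which makes the Whittaker character $\psi$ of $\fL N$ canonical. A local coordinate trivializes this twist, and we omit it from the notation.

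\subsubsection{}\label{sss:fib}
A \emph{chart} is an affine open $S=\on{Spec}R\subset X^d$, with a local coordinate $z$ that identifies the formal neighbourhood of the divisor $\sum x_i$ with that of $p=\prod(z-z(x_i))$ in $\mathbb A^1\times S$. Charts cover $X^d$. Put $O=\lim R[z]/p^n$ and $K=O[1/p]$.

Let $\fp\subset R$ be a prime with residue field $k$, and suppose $p$ has $r$ distinct roots in $k$. The fibre at $\fp$ of each category below is obtained from the corresponding category for $G^r$ at a single point by extending scalars to $k$. We use three standard facts.
\begin{enumerate}
\item[(F1)] An object of an $R$-linear DG category vanishes if all its fibres do.
\item[(F2)] A complex $C$ of $R$-modules is coconnective if $\RHom_{R_\fp}(k,C_\fp)$ is coconnective for every $\fp$. This operation is a shift of the fibre, so it commutes with $R$-linear functors.
\item[(F3)] An $R$-linear functor between compactly generated categories that preserves compact objects is fully faithful, resp.\ an equivalence, if it is so on all fibres.
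\end{enumerate}
For (F3), apply (F1) to the unit and counit of the adjunction.

\subsubsection{}
The category $\KL_S=\KL_\kappa(G)_S$ is the ind-completion of the subcategory of the bounded derived category of $(\gk,\fL^+G)$-modules over $R$ generated by the induced modules $\ind V$. Here $V$ runs over representations of $\fL^+G$ that are finite projective over $R$. Every representation is a quotient of a sum of such $V$, by the resolution property \cite{Th}. The $\ind V$ generate the connective part of the $t$-structure. The vacuum module is $\bV_0=\ind R$.

We define $\Whit_S=\Whit_\kappa(G)_S$ as the $(\fL N,\psi)$-coinvariants of the category $D_\kappa(\Gr)_S$ of twisted $D$-modules relative to $S$. The comparison with invariants is made in Section \ref{ss:inv}.

Drinfeld--Sokolov reduction $\DS:\gk\mod_S\to R\mod$ is a factorization functor, and factors through Whittaker coinvariants. Its cohomology groups lie in the abelian category $\sW\mod_S^\heartsuit$ of chiral $\sW$-modules over $S$; see \cite[\S3.8]{BD2}. We put
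\[
\Phi(\sF)=\DS(\Gamma(\Gr,\sF))=\DS(\sF\star\bV_0),\qquad \Psi=\DS|_{\KL}.
\]
Here $\star$ is convolution over $\fL^+G$. We write $\cKL$ and $\cPsi$ for the corresponding objects for $(\cG,\ck)$.

\subsection{The adolescent Whittaker construction}

\subsubsection{}\label{sss:adol}
Following \cite{Ra}, for $n\geqslant1$ put
\[
H_n=\Ad_{p^{-n\crho}}\{g\in G(O): g \bmod p^n\in N\}.
\]
This is a prounipotent group scheme over $S$, and $\psi$ extends from $H_n\cap\fL N$ to a character trivial on $H_n\cap\fL B^-$. Put
\[
\sC_n=D_\kappa(\Gr)_S^{H_n,\psi},\qquad \sG_n=\gk\mod_S^{H_n,\psi},\qquad P_n=\ind_{\on{Lie}H_n}^{\gk}\psi,\qquad P_0=\bV_0.
\]

As $R$ is regular, the compact objects of $\sC_n$ are the bounded complexes with coherent cohomology, and every object of $\sC_n^\heartsuit$ is a union of coherent ones. The compact object $P_n$ generates $\sG_n$ and its connective part. Hence a compact connective object of $\sG_n$ is a retract of a finite extension of objects $P_n[i]$ with $i\geqslant0$.

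Since $\Gr$ is ind-proper, convolution with a compact $\sF\in\sC_n$ has a right adjoint, given by convolution with a kernel $\sF^\dagger$; cf.\ \cite[\S22]{FG1}. In particular, $\sF\star-:\KL_S\to\sG_n$ preserves compact objects.

\subsubsection{}
Let $c=2\langle\rho,\crho\rangle$. Put $\DS_n=\DS[-ndc]$, and let $\iota_n:\sC_n\to\Whit_S$ be the projection to coinvariants shifted by $[-ndc]$. Then
\begin{equation}\label{e:colim}
\Whit_S\simeq\on{colim}_n\sC_n,
\end{equation}
with transition functors $\iota_{n,m}=\Av_*^{H_m,\psi}[(m-n)dc]$. This is formal. The coinvariants are the colimit over $m$ of the invariants for $(H_m\cap\fL N,\psi)$. The latter are the colimit over $n\geqslant m$ of the invariants for $(H_m\cap H_n,\psi)$, and the diagonal $m=n$ is cofinal.

\subsubsection{}\label{sss:raskin}
Now work at a point, so that $R=\bC$ and $p=t$. Let $w_1,w_2,\ldots$ be free generators of $\sW$, of conformal weights $d_1,d_2,\ldots$. For $f\in K$, let $w_i[f]$ be the mode $\on{Res}w_i(t)f(t)dt$. We use the following results.
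\begin{enumerate}
\item[(R1)] For $n\geqslant1$, $\DS_n$ lifts to a $t$-exact, fully faithful functor $\sG_n\to\sW\mod$ \cite[\S2 and \S5]{Ra}.
\item[(R2)] For $n\geqslant0$, $\DS_n(P_n)$ lies in degree $0$. Its associated graded is the polynomial ring on $\bigoplus_i w_i\otimes K/t^{nd_i}O$. Thus, for any bases of the spaces $K/t^{nd_i}O$, the ordered monomials in the corresponding modes, applied to the canonical vector, form a basis \cite[\S4]{Ra}.
\item[(R3)] For $n\geqslant1$, the $\iota_n$ are equivalences and the $\iota_{n,m}$ are $t$-exact \cite[\S2]{Ra}, \cite[\S3]{DR}.
\end{enumerate}
At a point we identify $\Whit$ with $\sC_1$, and regard $\sG_1$ as a subcategory of $\sW\mod$.

\subsection{Highest weight modules}

\subsubsection{}
The $H_1$-orbits on $\Gr$ that support Whittaker sheaves are those of $t^\mu$, for $\mu$ dominant. They give standard, simple and costandard objects $j^\psi_{\mu,!}$, $j^\psi_{\mu,!*}$ and $j^\psi_{\mu,*}$. For $\mu=0$ the three agree, and we write $j_0^\psi$. We have $\Psi=j_0^\psi\star-$.

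We write $\bV_\lambda$ and $\bV_\lambda^\vee$ for Weyl modules and their contragredients. They have finite length at negative level, and the compact objects of $\KL$ are then the bounded complexes with finite length cohomology. In both $\Whit$ and $\KL$, a standard object and the costandard object with the same label have the same composition factors. The complex $\RHom$ from a standard object to a costandard one is $\bC$ if the labels agree, and zero otherwise.

\subsubsection{}\label{sss:wfacts}
Verma modules $M(\gamma)$ and simple modules $L(\gamma)$ for $\sW$ are indexed by $\gamma\in\ft^*/W_f$. We normalize this so that the vacuum has highest weight $\gamma_{0,0}$, where
\[
\gamma_{\lambda,\mu}=\lambda+\rho-\bk(\mu+\crho).
\]
Let $I'$ be the Iwahori subgroup obtained by applying $\Ad_{t^{-\crho}}$ to the preimage of $B^-$ in $\fL^+G$. For any character $\chi$, let $\Xi=\Av_*^{H_1,\psi}[\dim N]$, viewed as a functor on $(I',\chi)$-equivariant objects. On $D_\kappa(\Gr)$ it is $t$-exact, and every simple object of $\Whit$ is the image of a simple object for some $\chi$; see \cite{BBM} and \cite[\S3.2]{CDR}.

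We use the following results. For reductive $\fg$ they follow from the simple case by tensoring with Fock modules.
\begin{enumerate}
\item[(W1)] The Miura maps identify the $\sW$-algebras of $(\fg,\kappa)$ and $(\check\fg,\ck)$ as conformal vertex algebras. This holds at all nondegenerate levels and in families of levels \cite{FF}, \cite[Appendix]{AFO}. A highest weight $\check\gamma$ for $\check\fg$ corresponds to $\gamma=-\bk(\check\gamma)$.
\item[(W2)] On Category $\OO$ for $I'$, the functor $\DS_1\circ\,\Xi$ is the minus reduction of \cite{FKW}. It is $t$-exact, and takes Verma modules to Verma modules and dual Verma modules to dual Verma modules. It takes a simple module to a simple module if its highest weight is antidominant for the finite root system, and to zero otherwise \cite[\S7]{Ar}; see also \cite[\S5]{DR}.
\item[(W3)] The object $T_{\lambda,\mu}=j^\psi_{\mu,*}\star\bV_\lambda$ is the twisted reduction of $\bV_\lambda$ studied in \cite{AF}. As $\kappa$ varies, these are the fibres of a family of $\sW$-modules with free graded pieces of finite rank. The piece of lowest conformal weight has rank one and highest weight $\gamma_{\lambda,\mu}$. At irrational levels $T_{\lambda,\mu}$ is simple \cite[Theorems 2.1 and 2.3, \S4]{AF}.
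\end{enumerate}
In (W3), the highest weight is computed in \cite{AF} at irrational levels. It depends algebraically on the level, so the formula holds throughout the family.

\section{The two functors at a point}\label{s:point}

In this section and the next, $G$ is any connected reductive group and $\kappa$ is negative.

\subsection{Overview of the argument}
Both $\Phi$ and $\Psi$ are obtained from the pairing
\[
\star:\Whit\otimes\KL\to\sW\mod
\]
by fixing one argument. We first show that the pairing is exact and takes pairs of simple objects to semisimple modules. We then compute homomorphisms between its values in terms of the spherical Hecke category. Together these show that $\Phi$ and $\Psi$ are hereditary. It follows that they take standard objects to highest weight modules, which we identify by deforming the level.

\subsection{Exactness}
Let $\Sph=D_\kappa(\fL^+G\backslash\fL G/\fL^+G)$. Its simple objects are intermediate extensions $\IC_\nu$ from the orbits $\Gr^\nu$, for certain dominant $\nu$. Its heart is semisimple, by the parity of their stalks \cite{FL}, \cite{Re}.

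\begin{lem}\label{l:conv}
Let $A$ and $B$ be finite length objects in the hearts of $D_\kappa(I,\chi\backslash\fL G/\fL^+G)$ and $D_\kappa(\fL^+G\backslash\fL G/I)$. Then $A\star B$ lies in the heart. If $A$ and $B$ are simple, it is semisimple.
\end{lem}

\begin{proof}
Lusztig's bound \cite[Theorem 7.2]{Lu} says that the coefficient of $T_w$ in the product $T_xT_y$ in the affine Hecke algebra has degree at most
\[
\tfrac12\bigl(\ell(x)+\ell(y)-\ell(w)+\dim N\bigr)
\]
in $q$. This coefficient counts the points of the fibre over $w$ of $IxI\times^I IyI/I\to\fL G/I$, so the same number bounds the dimension of that fibre. Hence, for any twisting, the convolution over $I$ of two standard objects lies in degrees $\leqslant\dim N$. Dually, that of two costandard objects lies in degrees $\geqslant-\dim N$. So the convolution over $I$ of any two objects of the hearts lies in degrees $[-\dim N,\dim N]$.

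Apply this to $B$ and the $t$-exact pullback of $A$ to $\fL G/I$. Their convolution over $I$ is filtered by the objects
\[
(A\star B)\otimes H^i(G/B)[\dim N-i],\qquad 0\leqslant i\leqslant2\dim N.
\]
The top cohomology of $A\star B$ survives in the term $i=2\dim N$, and the bottom cohomology in the term $i=0$. Thus $A\star B$ lies in degree $0$. The last assertion is the decomposition theorem \cite{Mo}.
\end{proof}

All Iwahori subgroups are conjugate, so the lemma also holds with $I'$ acting on the left.

\subsubsection{}\label{sss:kt}
Let $a$ be an antidominant weight, so that the Verma module $M_a$ is simple. For $w\in\widetilde W$, the standard and costandard objects $j_{w,!}$ and $j_{w,*}$ take $M_a$ to the Verma module and the dual Verma module of highest weight $w\cdot a$; see \cite{KT} and \cite[\S3.3]{CDR}. It follows that $-\star^IM_a$ is $t$-exact on Iwahori-equivariant objects, and takes simple objects to simple modules or to zero.

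Every simple object of $\KL^\heartsuit$ has the form $B\star^IM_a$, with $a$ integral and antidominant and $B$ simple and $\fL^+G$-equivariant. Indeed, as $\kappa$ is negative, its highest weight is $w\cdot a$ for some such $a$. Take $w$ of minimal length and $B=j_{w,!*}$. Since $w\cdot a$ is dominant, $sw<w$ for every simple reflection $s\in W_f$, which gives the equivariance.

\begin{pro}\label{p:exact}
If $\sF\in\Whit$, $A\in\Sph$ and $M\in\KL$ lie in the hearts, then so do $\sF\star A$, $A\star M$ and $\sF\star M$. If $\sF$ and $M$ are simple, then $\sF\star M$ is a semisimple $\sW$-module of finite length.
\end{pro}

\begin{proof}
We may assume all three objects are simple. Write $\sF=\Xi(A')$ with $A'$ simple, and $M=B\star^IM_a$ as above. Then
\[
\sF\star A=\Xi(A'\star A),\qquad A\star M=(A\star B)\star^IM_a,\qquad \sF\star M=\Xi\bigl((A'\star B)\star^IM_a\bigr).
\]
Now apply Lemma \ref{l:conv}, Section \ref{sss:kt} and (W2).
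\end{proof}

\subsection{Homomorphisms}

\begin{lem}\label{l:vanish}
For $\nu\neq0$ we have $\Hom(j_0^\psi\star\IC_\nu,j_0^\psi)=0$ and $\Hom(\bV_0,\IC_\nu\star\bV_0)=0$.
\end{lem}

\begin{proof}
Let $S^0\subset\Gr$ be the $\fL N$-orbit of the base point. The first space is dual to
\[
H^0_c(S^0,\IC_\nu\otimes e^{-\psi}).
\]
Since $S^0\cap\Gr^\eta$ is empty or of pure dimension $\langle\rho,\eta\rangle$ \cite{MV}, only the open orbit contributes. Each irreducible component of $S^0\cap\Gr^\nu$ contributes the top compactly supported cohomology of $e^{-\psi}\otimes\mathscr L$. Here $\mathscr L$ is a regular singular connection of rank one, which compares the trivializations of the twisting on $S^0$ and on $\Gr^\nu$.

In the untwisted case this cohomology vanishes \cite[Theorem 1]{FGV}. So $\psi$ is nonconstant on every component. Then $e^{-\psi}\otimes\mathscr L$ is irregular on every component, and its top cohomology vanishes for any $\mathscr L$.

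The second space consists of the $\fL^+G$-invariant global sections of $\IC_\nu$. We argue with symbols, as is done at the critical level in \cite[\S8]{BD1}. Embed $\IC_\nu$ in the $*$-extension from $\Gr^\nu$, and filter the latter by order in the normal directions. The symbol at $t^\nu$ of a nonzero invariant section is a nonzero vector of
\[
\on{Sym}\bigl(\fg(K)/(\fg(O)+\Ad_{t^\nu}\fg(O))\bigr)\otimes\ell
\]
fixed by the stabilizer $Z\subset\fL^+G$ of $t^\nu$. Here $\ell$ is a line on which $T$ acts by $-\kappa(\nu)+\kappa_c(\nu)=-\bk(\nu)$. The first term comes from the twisting, and the second from the canonical bundle of $\Gr^\nu$. This weight is nonzero because $\kappa$ is nondegenerate.

By the residue pairing, the symbol is a polynomial function on
\[
\mathfrak z=\on{Lie}Z=\fg(O)\cap\Ad_{t^\nu}\fg(O).
\]
It is semi-invariant under $Z$, for a character that is nontrivial on $T$. So it vanishes on $\ft(O)$, where $T$ acts trivially, and hence on $Z\cdot\ft(O)$. But $\ft(O)+[\mathfrak z,h]=\mathfrak z$ for regular $h\in\ft$, so $Z\cdot\ft(O)$ is dense in every finite-dimensional quotient of $\mathfrak z$. The symbol is therefore zero, a contradiction.
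\end{proof}

\begin{pro}\label{p:hom}
For $\sF,\sF'\in\Whit^\heartsuit$ and $M,M'\in\KL^\heartsuit$ of finite length,
\[
\Hom_\sW(\sF\star M,\sF'\star M')\simeq\bigoplus_\nu\Hom(\sF\star\IC_\nu,\sF')\otimes\Hom(M,\IC_\nu\star M').
\]
The summand $\nu=0$ is given by the functoriality of convolution.
\end{pro}

\begin{proof}
Put $A=\sF^\dagger\star\sF'\in\Sph$. By adjunction and (R1),
\[
\RHom(B,A)=\RHom(\sF\star B,\sF')\quad\text{for }B\in\Sph,\qquad
\RHom(\sF\star M,\sF'\star M')=\RHom(M,A\star M').
\]
By the first formula and Proposition \ref{p:exact}, $A$ is coconnective. As $\Sph^\heartsuit$ is semisimple,
\[
H^0(A)=\bigoplus_\nu\Hom(\sF\star\IC_\nu,\sF')\otimes\IC_\nu.
\]
By Proposition \ref{p:exact} again, $A\star M'$ is coconnective with zeroth cohomology $H^0(A)\star M'$. The second formula now gives the claim.
\end{proof}

\begin{theo}\label{t:point}
The functors $\Phi$ and $\Psi$ are $t$-exact and induce hereditary functors to $\sW\mod^\heartsuit$. The modules $\Phi(j^\psi_{\mu,!})$ and $\Psi(\bV_\lambda)$ are quotients of $M(\gamma_{0,\mu})$ and $M(\gamma_{\lambda,0})$ respectively.
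\end{theo}

\begin{proof}
Let $\theta$ be either functor. It is $t$-exact by Proposition \ref{p:exact}. Take $M=M'=\bV_0$, or $\sF=\sF'=j_0^\psi$, in Proposition \ref{p:hom}. By Lemma \ref{l:vanish}, $\theta$ is fully faithful on objects of finite length.

The object $j_0^\psi$ is simple. So is $\bV_0$: by (W3) and (R2) it is a highest weight module, and its simplicity at negative level is \cite[Theorem 0.2.1]{GK}. Hence $\theta$ takes a simple object to a semisimple module whose endomorphism ring is $\bC$, that is, to a simple module.

A nonzero submodule of $\theta(M)$ meets $\theta(M_0)$ for some $M_0\subset M$ of finite length. It therefore contains a simple submodule isomorphic to $\theta(L)$, for a composition factor $L$ of $M_0$. By full faithfulness, its inclusion comes from a map $L\to M_0$. This verifies \eqref{e:her}.

For fixed $\lambda$, the weights $\gamma_{\lambda,\mu}$ lie in distinct $W_f$-orbits, and likewise for fixed $\mu$. Indeed, on a simple factor of rational level they are strictly dominant. On a factor of irrational level, the two terms $\lambda+\rho$ and $\bk(\mu+\crho)$ can be separated over $\mathbb Q$.

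Now $\Phi(j^\psi_{\mu,!})$ has the same composition factors as $T_{0,\mu}$, and these include $L(\gamma_{0,\mu})$ by (W3). By induction on $\mu$, it follows that $\Phi(j^\psi_{\mu,!*})=L(\gamma_{0,\mu})$. As $\Phi$ is hereditary, this module is the unique simple quotient of $\Phi(j^\psi_{\mu,!})$. So $\Phi(j^\psi_{\mu,!})$ is generated by its line of lowest conformal weight. The same argument applies to $\Psi(\bV_\lambda)$.
\end{proof}

\subsection{Standard objects}

\begin{pro}\label{p:std}
For every dominant coweight $\mu$ of $G$, there is an isomorphism of $\sW$-modules
\[
\Phi(j^\psi_{\mu,!})\simeq\cPsi(\bV_\mu).
\]
\end{pro}

\begin{proof}
Deform $\bk$ to $(1+\eps)\bk$ over $A=\bC[\![\eps]\!]$, and put $A_n=A/\eps^n$. Let $M_A(\gamma_{\lambda,\mu})$ be the Verma module over the deformed $\sW$-algebra, where $\gamma_{\lambda,\mu}$ is formed with the deformed level. Let $Q_{\lambda,\mu}$ be its image in the simple quotient of its generic fibre.

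We claim that if $E=j^\psi_{\mu,!}\star\bV_\lambda$ is a quotient of $M(\gamma_{\lambda,\mu})$, then $E\simeq Q_{\lambda,\mu}/\eps$.

The Weyl module, and the rank one connection on the orbit of $t^\mu$, have flat deformations to the $A_n$-valued level. Taking the $!$-extension, convolution and reduction over $A_n$ gives a $\sW$-module $E_n$. By the long exact sequences for the $\eps$-adic filtration, $E_n$ lies in degree $0$, is flat over $A_n$, and reduces to $E_{n-1}$. Take the limit in each conformal weight. We obtain a module $E_A$, with free graded pieces of finite rank, such that $E_A/\eps=E$.

The map $j^\psi_{\mu,!}\to j^\psi_{\mu,*}$ induces a map from $E_n$ to the deformation of $T_{\lambda,\mu}$ over $A_n$. Modulo $\eps$ it is nonzero: its image is $j^\psi_{\mu,!*}\star\bV_\lambda$, which is nonzero because $j^\psi_{\mu,!*}\star\bV_0$ and $j^\psi_0\star\bV_\lambda$ are nonzero and we only use the cases $\lambda=0$ and $\mu=0$. Since $E$ is generated by its lowest line, the map is an isomorphism in lowest conformal weight. By (W3), the lowest piece of $E_A$ therefore has highest weight $\gamma_{\lambda,\mu}$. We get a map $M_A(\gamma_{\lambda,\mu})\to E_A$, and it is surjective by Nakayama's lemma.

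The generic fibre of $E_A$ has the graded dimension of $T_{\lambda,\mu}$. The level is irrational over the fraction field of $A$, so by (W3) this is also the graded dimension of the simple quotient. Hence the generic fibre of $E_A$ is simple. As $E_A$ is torsion free, $E_A\simeq Q_{\lambda,\mu}$, which proves the claim.

By Theorem \ref{t:point}, the claim applies to $(0,\mu)$ for $G$ and to $(\mu,0)$ for $\cG$. By (W1), the two deformed $\sW$-algebras and the two highest weights agree. So the two lattices $Q$ agree, and so do their reductions.
\end{proof}

\section{The factorizable equivalence}\label{s:ran}

Until Section \ref{ss:fact}, fix a chart $S=\on{Spec}R$ and an integer $n\geqslant1$. Put
\[
\Phi_n=\Phi\circ\iota_n=\DS_n(-\star\bV_0).
\]

\subsection{Finiteness}

\begin{lem}\label{l:pbw}
For $m\geqslant0$, the complex $\DS_m(P_m)$ is a cyclic $\sW$-module in degree $0$.
\end{lem}

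\begin{proof}
The generator of $P_m$, tensored with the ghost vacuum for the lattice $\Ad_{p^{-m\crho}}\mathfrak n(O)$, is a cocycle. Let $v$ be its class. The $R$-module $K/p^{md_i}O$ is free, with basis the elements $z^jp^l$ for $0\leqslant j<d$ and $l<md_i$.

Let $E$ be the free $R$-module on the ordered monomials in the modes $w_i[z^jp^l]$. Applying these monomials to $v$ gives a map of complexes $E\to\DS_m(P_m)$. At a prime where the roots of $p$ have multiplicities $m_1,\ldots,m_r$, the fibre of $P_m$ is the tensor product of the modules $P_{mm_1},\ldots,P_{mm_r}$ at single points. So by (R2) our map is an isomorphism on every fibre. By (F1) it is an isomorphism.
\end{proof}

\begin{pro}\label{p:fin}
Let $\sF\in\sC_n$ and $M\in\KL_S$ be compact and connective. Then $\DS_n(\sF\star M)$ is connective, and its zeroth cohomology is a finitely generated $\sW$-module.
\end{pro}

\begin{proof}
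The object $\sF\star M\in\sG_n$ is compact, so its top cohomology $Q$ is finitely generated over $\gk$. Suppose $Q$ sits in positive degree. The fibres of $\sF\star M$ are connective by Proposition \ref{p:exact}, so $Q_\fp/\fp Q_\fp=0$ for every $\fp$.

Take $\fp$ minimal over the annihilator of $Q$ in $R$. Then $\fp$ acts nilpotently on $Q_\fp$, so $Q_\fp=0$. By finite generation, an element outside $\fp$ kills $Q$, which is a contradiction.

Thus $\sF\star M$ is connective. It is therefore a retract of a finite extension of objects $P_n[i]$ with $i\geqslant0$, and Lemma \ref{l:pbw} gives the claim.
\end{proof}

\subsection{Embeddings in families}

\begin{theo}\label{t:fam}
The functors $\Phi_n:\sC_n\to R\mod$ and $\Psi:\KL_S\to R\mod$ are $t$-exact. They induce hereditary functors to $\sW\mod_S^\heartsuit$, which preserve finite generation.
\end{theo}

\begin{proof}
Both functors are left $t$-exact, by (F2) and Theorem \ref{t:point}. By Proposition \ref{p:fin}, $\theta=\Phi_n$ is also right $t$-exact and preserves finite generation. We show that these properties make $\theta$ hereditary. On objects that are modules over a residue field of $R$, it is hereditary by Theorem \ref{t:point}.

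Let $M\neq0$. Among the annihilators in $R$ of nonzero subobjects of $M$, choose a maximal one $\fp$, say that of $M_0$. Then $\fp$ is prime and $M_0$ embeds in its localization $(M_0)_\fp$. So $\theta(M_0)_\fp=\theta((M_0)_\fp)\neq0$. Hence $\theta$ is faithful.

Next let $0\neq Q\subset\theta(M)$, and let $\fp$ be an associated prime of the $R$-module $Q$. Write $[\fp]$ for the subobject killed by $\fp$. Then $Q[\fp]_\fp$ is a nonzero submodule of $\theta(M[\fp]_\fp)$. It therefore equals $\theta(M_1)$ for some nonzero $M_1\subset M[\fp]_\fp$.

Choose a finitely generated $M_2\subset M[\fp]$ whose image in $M[\fp]_\fp$ is nonzero and lies in $M_1$. The image of $\theta(M_2)$ in $\theta(M)/Q$ is finitely generated and has zero localization at $\fp$. So it is killed by some $f\notin\fp$. Then $fM_2\neq0$ and $\theta(fM_2)\subset Q$. This is \eqref{e:her}.

It remains to treat $\Psi$. Let $\delta$ be the delta $D$-module along the unit section of $\Gr$, and put
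\[
j_0^\psi=\Av_*^{H_1,\psi}(\delta)[dc]\in\sC_1.
\]
This is a bounded object, and $\Psi=\DS_1(j_0^\psi\star-)$. By Lemma \ref{l:pbw}, $\Phi_1(j_0^\psi)=\DS(P_0)$ is a cyclic module in degree $0$. As $\Phi_1$ is $t$-exact and faithful on the heart, $j_0^\psi$ lies in the heart and is finitely generated. It is therefore compact. Now Proposition \ref{p:fin} shows that $\Psi$ is right $t$-exact and preserves finite generation, and the argument above applies to $\theta=\Psi$.
\end{proof}

In particular, a bounded object lies in the heart if its image under $\Phi_n$ or $\Psi$ does. The same holds for connectivity.

\subsection{Comparison of the images}

\begin{pro}\label{p:image}
If $E\in\cKL_S^\heartsuit$ is flat over $R$, then $\cPsi(E)$ lies in the essential image of $\sC_n^\heartsuit$ under $\Phi_n$.
\end{pro}

\begin{proof}
By Theorem \ref{t:fam} for $\cG$, the module $\cPsi(E)$ is torsion free, so it embeds in its generic fibre. As $\Phi_n$ is hereditary, we have the following principle:
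\begin{equation}\label{e:gen}
\cPsi(E)\text{ lies in the image of }\Phi_n\text{ if its generic fibre does.}
\end{equation}
It is thus enough to show, for every group and at a single point, that $\cPsi(\cKL^\heartsuit)$ is contained in $\Phi(\Whit^\heartsuit)$. We then apply this to $G^d$.

For this, take $X=\mathbb A^1$ and the chart $S=\mathbb A^m$. Let $V$ be the ring of functions on the smooth group scheme $\cG(R[z]/p)$ over $S$, and put $E=\ind V$. This is flat over $R$. Its generic fibre is induced from the regular representation of $\cG^m$, so it is a direct sum of Weyl modules for $\cG^m$. By Proposition \ref{p:std} for $G^m$ and \eqref{e:gen}, $\cPsi(E)$ lies in the image of $\Phi_n$.

So does its fibre at the origin, which is a quotient of it. That fibre is
\[
\cPsi\bigl(\ind\bC[\cG(\bC[t]/t^m)]\bigr).
\]
Its preimage is killed by the maximal ideal of the origin, so it is an object of $\Whit^\heartsuit$ at a point.

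Every finite-dimensional representation of $\fL^+\cG$ embeds in a sum of copies of $\bC[\cG(\bC[t]/t^m)]$ for some $m$. Every object of $\cKL^\heartsuit$ is a quotient of a sum of modules induced from such representations. The image of $\Phi$ is closed under sums and subquotients, so we are done.
\end{proof}

\subsection{The equivalence over a chart}
Let $\sE\subset\cKL_S^\heartsuit$ consist of the objects that are compact and flat over $R$.

\begin{lem}\label{l:univ}
Let $\sD$ be an $R$-linear DG category with a $t$-structure. Restriction identifies the $R$-linear functors $\cKL_S\to\sD$ that send $\sE$ into $\sD^\heartsuit$ with the $R$-linear exact functors $\sE\to\sD^\heartsuit$.
\end{lem}

\begin{proof}
The subcategory $\sE$ is closed under extensions and kernels of surjections, and contains the generators $\ind V$. Given a surjection $M\to E$ with $E\in\sE$, there is a map $\ind V\to M$ whose composite to $E$ is surjective. So $D^b(\sE)\to D^b(\cKL_S^\heartsuit)$ is fully faithful \cite[\S12]{Ke}, and $\cKL_S$ is the ind-completion of $D^b(\sE)$.

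Now $D^b(\sE)$ is the quotient of the DG category of bounded complexes in $\sE$ by the acyclic ones. Since $\RHom$ between objects of $\sD^\heartsuit$ is coconnective, a DG functor $\sE\to\sD$ with values in the heart is the same as an ordinary functor. The claim follows.
\end{proof}

By Theorem \ref{t:fam} and Proposition \ref{p:image}, $E\mapsto\Phi_n^{-1}\cPsi(E)$ is an exact functor $\sE\to\sC_n^\heartsuit$. Applying the lemma to $\sD=\sC_n$ and to $\sD=R\mod$, we obtain
\[
\mathsf F_n:\cKL_S\to\sC_n,\qquad \eta_n:\Phi_n\circ\mathsf F_n\simeq\cPsi.
\]
The isomorphism $\eta_n$ is $\sW$-linear on $\sE$. It is then $\sW$-linear on the whole heart, since every object there is a quotient of a sum of objects of $\sE$.

\begin{theo}\label{t:chart}
The functor $\mathsf F_n$ is a $t$-exact equivalence. The functor $\iota_n:\sC_n\to\Whit_S$ is an equivalence.
\end{theo}

\begin{proof}
For $E\in\sE$, the module $\Phi_n\mathsf F_n(E)=\cPsi(E)$ is finitely generated. So $\mathsf F_n(E)$ is finitely generated, hence compact. By (F3), it is enough to show that each fibre $\mathsf F$ of $\mathsf F_n$ is an equivalence.

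The functor $\mathsf F$ preserves compact objects, and these are bounded. Since $\Phi\circ\mathsf F\simeq\cPsi$, it is $t$-exact on compact objects and is given on the heart by $\Phi^{-1}\cPsi$. It is therefore hereditary, and $\mathsf F(\bV_\mu)\simeq j^\psi_{\mu,!}$ by Proposition \ref{p:std}.

It follows that $\mathsf F(\bV_\mu^\vee)$ has socle $j^\psi_{\mu,!*}$ and the same composition factors as $j^\psi_{\mu,!}$. It thus embeds in $j^\psi_{\mu,*}$, and equals it by comparing lengths. As $\mathsf F$ is faithful on the heart, it induces isomorphisms
\[
\RHom(\bV_\mu,\bV_\nu^\vee)\xrightarrow{\sim}\RHom(j^\psi_{\mu,!},j^\psi_{\nu,*}).
\]
On each side, the compact objects are generated by the standard objects, and also by the costandard ones. So $\mathsf F$ is an equivalence, and hence so is $\mathsf F_n$.

The functor $\mathsf F_n$ is right $t$-exact by construction. If $\sF\in\sC_n$ is compact and connective, then $\mathsf F_n^{-1}(\sF)$ is bounded and has connective image under $\cPsi$, so it is connective. Hence $\mathsf F_n$ is $t$-exact.

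Finally, let $m\geqslant n$ and $E\in\sE$. The object $\iota_{n,m}\mathsf F_n(E)$ is bounded, and its image under $\Phi_m$ is the $\sW$-module $\cPsi(E)$. So it is naturally isomorphic to $\mathsf F_m(E)$, and $\iota_{n,m}\circ\mathsf F_n\simeq\mathsf F_m$ by Lemma \ref{l:univ}. All transition functors in \eqref{e:colim} are therefore equivalences, and so are the $\iota_n$.
\end{proof}

\subsection{Factorization}\label{ss:fact}
Let $S'=\on{Spec}R'$ be an affine scheme of finite type, with a map to $\Ran$ that lifts to a chart. Every map from a scheme of finite type to $\Ran$ is of this form Zariski locally. Sheaves of categories on $\Ran$, and functors between them, are determined by their values on such $S'$.

Let $\mathfrak F(S')$ be the space of pairs $(\mathsf F,\eta)$, where:
\begin{enumerate}
\item $\mathsf F:\cKL_{S'}\to\Whit_{S'}$ is an $R'$-linear functor that preserves compact objects;
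\item $\eta:\Phi\circ\mathsf F\simeq\cPsi$ is an isomorphism of $R'$-linear functors that is $\sW$-linear on objects of the heart.
\end{enumerate}
This definition does not refer to a chart. As before, $\sW$-linearity may be tested on a set of generators of the heart. Consequently such pairs are preserved by base change, and by external products over disjoint collections of points.

\begin{lem}\label{l:contr}
The space $\mathfrak F(S')$ is contractible.
\end{lem}

\begin{proof}
Choose a lift $S'\to S$ to a chart. The base change of $(\iota_1\mathsf F_1,\eta_1)$ is a point of $\mathfrak F(S')$.

By Theorem \ref{t:chart}, $\Whit_{S'}$ is the category of $R'$-modules in $\sC_1$. It inherits a $t$-structure for which $\Phi$ is $t$-exact and hereditary. Its compact objects are bounded, because $R$ is regular.

Let $(\mathsf F,\eta)$ be any point of $\mathfrak F(S')$. We may regard $\mathsf F$ as an $R$-linear functor out of $\cKL_S$. For $E\in\sE$, the object $\mathsf F(E\otimes_RR')$ is compact, and its image under $\Phi$ lies in degree $0$ since $E$ is flat. So it lies in the heart. By Lemma \ref{l:univ}, $\mathfrak F(S')$ is therefore a union of components of the space of lifts of the functor
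\[
\sE\to\sW\mod_{S'}^\heartsuit,\qquad E\mapsto\cPsi(E\otimes_RR'),
\]
along the fully faithful functor $\Phi$. That space is empty or contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:neg}]
Consider factorization functors $\mathsf F:\cKL\to\Whit$ that preserve compact objects, equipped with a factorization isomorphism $\Phi\circ\mathsf F\simeq\cPsi$ that is $\sW$-linear. The space of these is a limit of spaces $\mathfrak F(S')$. Here $S'$ maps to the disjoint locus in a power of $\Ran$, and the transition maps are given by base change and external product. By Lemma \ref{l:contr}, the limit is contractible.

Over each chart, the resulting functor is $\iota_1\mathsf F_1$. It is a $t$-exact equivalence by Theorem \ref{t:chart}. The proof of that theorem also identifies the images of the Weyl modules and their duals, and hence of the simple modules.
\end{proof}

\section{The tamely ramified equivalence}\label{s:tame}

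In this section $G$ is simple of adjoint type, $\kappa$ is negative, and we work at a point. Let $\OO$ be the category of finite length objects in the heart of $\cgk\mod^{\check I}$. Then $\cgk\mod^{\check I}$ is the ind-completion of $D^b(\OO)$; see \cite[\S3.5]{CDR}. We write $M_\nu$, $M_\nu^\vee$ and $L_\nu$, for $\nu\in\check\Lambda$, for its Verma, dual Verma and simple modules.

\begin{theo}\label{t:tame}
There is a $t$-exact equivalence $\cgk\mod^{\check I}\simeq\Whit_\kappa^{\aff}$. It takes $M_\nu$ to an object supported on the component of $t^\nu$.
\end{theo}

\subsection{Changing the level}
Let $h$ be the Coxeter number. We may assume the following.
\begin{enumerate}
\item[(i)] The weight $-2\rho$ is regular and antidominant for $\gk$.
\item[(ii)] The affine coroots of $\cgk$ of degree $1,\ldots,h-1$ are not integral on $\check\Lambda$.
\end{enumerate}

Both conditions are automatic if $\kappa$ is irrational. If $\kappa$ is rational, they hold after subtracting a large integer multiple of the Killing form, and this does not change $\Whit^{\aff}_\kappa$.

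It does not change $\OO$ either, by the following argument from \cite[\S3.5]{CDR}. Let $Q$ and $\check Q$ be the root and coroot lattices. The integral Weyl group of $\ck$ acts on $\check\Lambda$ as
\[
W_f\ltimes\{\nu\in\check Q:\bk(\nu)\in Q\}.
\]
This group, with its simple reflections, is the same for both levels. By Fiebig's theorem \cite{Fi}, a block of $\OO$ at negative level is determined by this Coxeter system and the stabilizer of its antidominant weight. So the blocks attached to a given orbit in $\check\Lambda$ at the two levels are equivalent.

\subsection{The two functors}

\subsubsection{}
Let $\OO^{\on{mon}}$ be the category of finite length $\cgk$-modules whose composition factors lie in $\OO$. Put $\gamma_\nu=\rho-\bk(\nu+\crho)$. The functor $\DS$ is exact on $\OO^{\on{mon}}$. It takes $M_\nu$, $M_\nu^\vee$ and $L_\nu$ to the Verma, dual Verma and simple $\sW$-modules of highest weight $\gamma_\nu$.

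This is the nondegenerate case of the plus reduction in \cite{FKW} and \cite[\S8]{Ar}, and it follows from (W2). Indeed, $\DS$ is the minus reduction composed with the intertwining functor from $\check I$ to $\check I'$. By (ii), that functor is a product of non-integral reflections, so it is a $t$-exact equivalence preserving all three kinds of module. The finite roots of $\check I'$ are non-integral too, so no simple module is killed.

\subsubsection{}
Let $\Whit^{\on{mon}}$ be the category of Whittaker $D$-modules on the enhanced affine flag variety that are $(-2\rho)$-monodromic along $T$. The logarithm of monodromy gives an action of $\ft$ on the identity functor of its heart. The heart of $\Whit^{\aff}_\kappa$ is the full subcategory on which this action vanishes.

By (i) and the localization theorem \cite[\S1.3]{DR}, global sections give a functor
\[
\Gamma:\Whit^{\on{mon}}\to\sW\mod
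\]
that is $t$-exact and preserves standard, costandard and simple objects. It is fully faithful, as a functor of DG categories, on each connected component of the flag variety. In particular, the image of the heart of each component is closed under extensions.

The standard object on the orbit of $t^\mu w$ goes to the Verma module of highest weight $-w\rho-\bk(\mu+\crho)$. This is conjugate under $W_f$ to $\gamma_\nu$, where
\begin{equation}\label{e:label}
\nu+\crho=w_0w^{-1}(\mu+\crho).
\end{equation}
Formula \eqref{e:label} is a bijection between the orbits supporting Whittaker sheaves and $\check\Lambda$, and $\nu\equiv\mu$ modulo $\check Q$.

Working with one class in $\check\Lambda/\check Q$ at a time, we obtain an exact functor
\[
\mathsf F=\Gamma^{-1}\circ\DS:\OO^{\on{mon}}\to\Whit^{\on{mon},\heartsuit}.
\]
It matches the standard, costandard and simple objects bijectively.

\subsection{Monodromy}

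\begin{lem}\label{l:mon}
For $M\in\OO$, the logarithm of monodromy vanishes on $\mathsf F(M)$.
\end{lem}

\begin{proof}
Fix a regular $\xi\in\ft$, and put $A=\bC[\![\eps]\!]$. Let $M_{\nu,A}$ be the Verma module over $A$ of highest weight $\nu+\eps\xi$. Then $\DS(M_{\nu,A}/\eps^n)$ is a flat deformation of $M(\gamma_\nu)$. It is therefore the Verma module over $A/\eps^n$ of highest weight $\gamma_\nu-\eps\bk(\xi)$.

Now deform the standard object on the orbit of $t^\mu w$ so that its logarithm of monodromy is $\eps\zeta$, where $\zeta\in\ft^*$. In the same way, its image under $\Gamma$ is the Verma module of highest weight $w(-\rho+\eps\zeta)-\bk(\mu+\crho)$. This is conjugate to $\gamma_\nu+\eps w_0\zeta$. Hence the logarithm of monodromy on $\mathsf F(M_{\nu,A}/\eps^n)$ is $\eps\zeta$, where $\zeta=-w_0\bk(\xi)$ does not depend on $\nu$.

Write $M$ as a quotient of a module induced from a finite-dimensional representation $V$ of $\check I$. Let $P$ be the $A$-free module induced from the twist of $V\otimes A$ by the character $\eps\xi$. It has a finite filtration by modules $M_{\nu,A}$. After inverting $\eps$, no real coroot is integral on their highest weights, so the filtration splits. Hence there is a finite sum $P'$ of modules $M_{\nu,A}$ with
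\[
\eps^nP\subset P'\subset P\quad\text{for some }n.
\]
Then $P/\eps\simeq\eps^nP/\eps^{n+1}P$ is an $A$-linear subquotient of $P'/\eps^{n+1}$, and so is $M$. The logarithm of monodromy is natural, so it acts on $\mathsf F(M)$ by $\eps\zeta$. But $\eps$ acts on $M$ by zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tame}]
By Lemma \ref{l:mon}, $\mathsf F$ restricts to an exact, faithful functor from $\OO$ to the heart of $\Whit_\kappa^{\aff}$. Extend it to $D^b(\OO)$ and then to the ind-completion. The extension matches the standard objects and the costandard objects, and induces isomorphisms on $\RHom$ from the former to the latter. As in the proof of Theorem \ref{t:chart}, it is an equivalence. It is $t$-exact because it matches the simple objects. The statement about components follows from \eqref{e:label}.
\end{proof}

\appendix

\section{Proof in the general case}

We deduce Theorem \ref{t:main} from Theorems \ref{t:neg} and \ref{t:tame}. The reductions follow the appendix of \cite{CDR}, carried out here in families.

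\subsection{Invariants and coinvariants}\label{ss:inv}
Let $\Whit^!_\kappa$ be the factorization category of $(\fL N,\psi)$-invariants in $D_\kappa(\Gr)$. It is dual to the coinvariants for $(-\kappa,-\psi)$. Renormalized averaging defines a factorization functor $\Theta:\Whit_\kappa\to\Whit^!_\kappa$; see \cite[\S1.3]{GLC}. We check that $\Theta$ is an equivalence at every nondegenerate level.

Such a level differs from a negative one by integer multiples of Killing forms. So over any chart, $\iota_1$ is an equivalence by Theorem \ref{t:chart}. Dually, so is $\Av_*^{H_1,\psi}:\Whit^!_{\kappa,S}\to\sC_1$.

The functor $\Theta$ is the colimit of the shifted averaging functors for the groups $H_m\cap\fL N$. The term $m=1$ gives a natural transformation from a shift of the identity of $\sC_1$ to $\Av_*^{H_1,\psi}\circ\,\Theta\circ\iota_1$. It is an isomorphism on fibres by \cite[Theorem 2.7.1]{Ra}, hence an isomorphism by (F1). So $\Theta$ is an equivalence.

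\subsection{Positive level}
Let $G$ be simple of adjoint type and let $\kappa$ be positive. Then $2\kappa_c-\kappa$ is negative, with dual level $2\ck_c-\ck$, and it differs from $-\kappa$ by the Killing form. By Section \ref{ss:inv}, Theorem \ref{t:neg} and the duality for Kazhdan--Lusztig categories \cite[\S2.2]{GLC}, we have factorization equivalences
\[
\Whit_\kappa(G)\simeq\Whit_{2\kappa_c-\kappa}(G)^\vee\simeq\KL_{2\ck_c-\ck}(\cG)^\vee\simeq\KL_{\ck}(\cG).
\]
The sign of $\psi$ is changed by conjugating by an element of $T$.

At a point, both sides are graded by $\pi_1(G)$: the left by components of $\Gr$, the right by characters of the centre of $\cG$. The equivalence of Theorem \ref{t:neg} preserves these gradings. Duality preserves the first and negates the second. We therefore compose with the Chevalley involution of $\cG$, and obtain an equivalence that preserves the gradings.

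\subsection{Finite isogenies}
For general $G$, put $G'=G_{\on{ad}}\times G/[G,G]$. The level is a sum of levels on the simple factors and on the torus. Taking the tensor product of the equivalences for these factors proves Conjecture \ref{c:sph} for $G'$, compatibly with the gradings by $\pi_1(G')$.

The isogenies $G\to G'$ and $\cG'\to\cG$ give factorization functors
\[
\Whit_\kappa(G)\to\Whit_\kappa(G'),\qquad \KL_{\ck}(\cG)\to\KL_{\ck}(\cG').
\]
Both preserve compact objects over a chart. At a point, each is the inclusion of the summands indexed by $\pi_1(G)\subset\pi_1(G')$. By (F3) they are fully faithful. By (F1), applied to the counits, their essential images consist of the objects all of whose fibres lie in these summands. So the equivalence for $G'$ restricts to one for $G$. This proves Conjecture \ref{c:sph}.

\subsection{The tamely ramified case}
For a torus, both sides of Conjecture \ref{c:tame} are sums of copies of the category of vector spaces indexed by $\check\Lambda$. For $G$ simple of adjoint type at positive level, dualize Theorem \ref{t:tame} as in the appendix of \cite{CDR}, and compose with the pinned automorphism $-w_0$ of $\cG$ to restore the grading. For general $G$, take the tensor product over the factors of $G'$ and pass to the summands indexed by $\pi_1(G)$. This completes the proof of Theorem \ref{t:main}.

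\end{document}
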